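# The trace formula for metaplectic double covers: temperedness at infinity and the spectrum of hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We stabilize the regular part of the trace formula, averaged over the adjoint group, for the metaplectic double cover of an anisotropic simply connected group of type $A_{2r-1}$, $D$ or $E$. When the group is compact at two places, we deduce that (1) an archimedean component of a genuine automorphic representation is tempered as soon as the real part of its infinitesimal character exceeds $1/2$ in absolute value on every coroot, (2) genuine cohomology is concentrated in the tempered range, and (3) on congruence hyperbolic manifolds of odd dimension $m\ge5$, the eigenvalues on $k$-forms twisted by the metaplectic sign are at least $(\frac{m-1}2-k)^2-\frac14$, at every level.

MSC (2020): **11F72**, 11F70, 11F75, 58J50.

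## 1. Introduction

In [Li12], Wen-Wei Li develops the local harmonic analysis required by the invariant trace formula for covering groups. The purpose of such a formula is to compare a cover with linear groups, and so to learn something about its genuine spectrum. We carry out a comparison for double covers of simply laced groups, and obtain

- a stabilization in terms of an explicit finite family of linear twisted spaces;
- a bound towards the Ramanujan conjecture at the archimedean places, which gives temperedness for all cohomological representations;
- a vanishing theorem for the cohomology of arithmetic groups twisted by the metaplectic sign;
- a spectral gap for hyperbolic manifolds that is within an absolute constant of that of hyperbolic space.

Let $F$ be a number field. Let $G$ be a simply connected, absolutely almost simple $F$-group of type $A_{2r-1}$, $D_r$, $E_6$, $E_7$ or $E_8$. Let $\tilde G(\mathbb A)$ be its metaplectic double cover, which splits over $G(F)$.

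For an irreducible representation $\pi$ of a real group, let $\nu(\pi)$ be the real part of its Langlands exponent, so that $\pi$ is tempered if and only if $\nu(\pi)=0$. For a real weight $\lambda$, let $p_c(\lambda)$ be the orthogonal projection of $\lambda$ onto the span of the roots $\alpha$ with $|\langle\lambda,\alpha^\vee\rangle|\le c$.

**Theorem A.** *Suppose that $G(F_w)$ is compact for two places $w$. Let $\pi$ be an irreducible genuine subrepresentation of $L^2(G(F)\backslash\tilde G(\mathbb A))$, let $v$ be an archimedean place, and let $\lambda_v$ be the infinitesimal character of $\pi_v$. Then*
$$\|\nu(\pi_v)\|\le\|p_{1/2}(\operatorname{Re}\lambda_v)\|.$$
*In particular, $\pi_v$ is tempered if $|\langle\operatorname{Re}\lambda_v,\alpha^\vee\rangle|>\frac12$ for every root $\alpha$.*

Suppose that $G(F_\infty)$ is simply connected as a Lie group, so that the cover splits uniquely over it. Fix a splitting over a compact open subgroup $K\subset G(\mathbb A_f)$, and put $\Gamma=G(F)\cap K$. The ratio of these splittings to the rational one is a character $\varepsilon:\Gamma\to\{\pm1\}$, the *metaplectic sign*.

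**Theorem B.** *Under the hypothesis of Theorem A, let $d$ be the dimension of the symmetric space of $G(F_\infty)$, and let $\ell_0$ be the difference between the rank of $G(F_\infty)$ and that of a maximal compact subgroup. For every $\Gamma,\varepsilon$ as above and every finite-dimensional complex representation $V$ of $G(F_\infty)$,*
$$H^i(\Gamma,V\otimes\varepsilon)=0\qquad\text{if }|2i-d|>\ell_0.$$

**Theorem C.** *Let $F$ be totally real of degree at least $3$, and let $G$ be a simply connected $F$-group with $G(F_\infty)=\mathrm{Spin}(m,1)\times(\text{compact})$, where $m\ge4$ has either parity. Let $\Gamma,\varepsilon$ be as above, with $\Gamma$ torsion-free. For $0\le k\le\frac m2-1$, every eigenvalue of the Hodge Laplacian on $\varepsilon$-twisted $k$-forms on $\Gamma\backslash\mathbb H^m$ is at least*
$$\Big(\frac{m-1}2-k\Big)^2-c_m,\qquad c_m=\begin{cases}1/4&m\text{ odd},\\1&m\text{ even}.\end{cases}$$
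*In particular $H^k(\Gamma,\varepsilon)=0$ for $k<\frac m2-1$.*

The number $(\frac{m-1}2-k)^2$ is the bottom of the $L^2$-spectrum of $\mathbb H^m$ on $k$-forms. Without the twist, all three theorems are false. For instance, lattices defined by quadratic forms have cohomology in every degree at deep enough level [MR]. By Theorem C, the double cover defined by $\varepsilon$ adds no class in degree $<\frac m2-1$, whatever the level.

The proofs rest on the identity
$$I(f)=\sum_{u\in\mathcal E}ST^u(f^u),$$
valid when $f$ is supported on regular semisimple elements at one finite place. Here

- $I(f)$ is the trace of $f$ on genuine automorphic forms, averaged over the adjoint group;
- $\mathcal E$ is the set of vertices of the Galois-fixed part of the fundamental alcove;
- $ST^u$ is the stable elliptic trace of a linear twisted space $H_u^\sharp$;
- $f^u$ is a transfer of $f$ along the squaring map.

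Squaring doubles infinitesimal characters, and a unitary representation with very regular infinitesimal character is tempered. Theorem A comes from these two facts.

Comparison through a power map goes back to Flicker and to Flicker–Kazhdan [FK] for $\mathrm{GL}(r)$. Adams and Herb [AH] use it to lift characters to double covers of simply laced real groups. Endoscopic transfer for $\mathrm{Mp}(2n)$ is due to Li [Li11]; for other covers see [Li20] and [LZ]. Our description of the cover follows Deligne [De] and Zhao [Zh]. The normalization by a cross-section imitates Kottwitz [Ko99].

Bergeron and Clozel [BC] used endoscopy to bound the untwisted spectrum of hyperbolic manifolds. Metaplectic forms of cohomological type are studied in [HL]. Nearly optimal gaps on functions, for random covers of surfaces of growing degree, are obtained in [HM]. Our passage from odd to even $m$ is an instance of the induction principle of [BLS].

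We use the following deep results on linear groups, each stated where it is needed:

- transfer and the fundamental lemma [Wa97, Wa06, Ng, Sh];
- the simple trace formula and the stabilization of its regular elliptic part [Ar88, La, Ar96];
- the theorem of Davis and Mason-Brown on the unitary dual [DM].

Neither the weighted fundamental lemma nor a classification of automorphic representations is used. The two compact places serve to obtain the simple trace formula, and we do not remove that hypothesis. We prove nothing about temperedness at finite places.

**Organization of this article.** In §2 we construct the cover and the spaces $H_u^\sharp$. In §3 we reduce transfer and the fundamental lemma to Lie algebras. In §4 we collect facts on real groups. In §5 we stabilize the trace formula and prove Theorem A. Theorems B and C are deduced in §6. The dependence is as follows.
$$\begin{array}{ccccc}\text{transfer (§3)}&\longrightarrow&\text{stabilization (§5.1)}&&\\&&\downarrow&&\\\text{unitarity bounds (§4)}&\longrightarrow&\text{Theorem A}&\longrightarrow&\text{Theorems B, C}\end{array}$$

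**General notation.** Let $G^*$ be the quasi-split inner form of $G$, with an $F$-pinning, maximal torus $T$ and Weyl group $W$. A bar denotes the image in the adjoint group. We identify $\Lambda=X_*(T)$ with $X^*(\bar T)$ by $\alpha^\vee\mapsto\alpha$, and normalize $\|\alpha\|^2=2$. Complex groups are viewed as real groups.

All orbital integrals are normalized by the square root of the Weyl discriminant $|D|$. The stable orbital integral $SO$ is the integral over all rational points of a geometric orbit. Measures on isogenous tori correspond through their Lie algebras. Adelic tori carry Tamagawa measures. In the ambient reductive groups, hyperspecial subgroups have volume $1$.

## 2. Covers and endoscopic spaces

### 2.1. Basic definitions

By a *cocycle* on an algebraic stack $\mathcal Y$, with values in a torsion étale sheaf $A$, we mean a point of the Picard $\infty$-groupoid attached to $R\Gamma(\mathcal Y,A)[3]$. It has a class in $H^3(\mathcal Y,A)$. If that class vanishes, its trivializations, always taken up to isomorphism, form a torsor under $H^2(\mathcal Y,A)$. We use three standard facts on geometric cohomology.

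1. For $G^*$ one has $H^1=H^2=0$ and $H^3(G^*,\mu_2)=\mathbb Z/2$.
2. If $M$ is semisimple and simply connected, then $BM$ has $H^1=H^2=H^3=0$.
3. If $S$ is a torus, then $BS$ has $H^1=H^3=0$ and $H^2(BS,\mu_N)=X^*(S)\otimes(\frac1N\mathbb Z/\mathbb Z)$.

Put $\mathcal X=[G^*/\bar G^*]$. A point of $\mathcal X$ is an inner twist of $G^*$ together with one of its elements. By (1), the $\mu_2$-cohomology of $\mathcal X$ relative to the unit section $B\bar G^*$ vanishes in degrees $\le2$ and is $\mathbb Z/2$ in degree $3$. There is therefore a canonical nontrivial $\mu_2$-cocycle $\tau$ on $\mathcal X$, trivialized along the unit section. The same vanishing on $[(G^*)^j/\bar G^*]$ gives a unique isomorphism
$$\tau(gh)\simeq\tau(g)+\tau(h),\tag{2.1}$$
and shows that it is associative.

Let $k=F_v$ and $y\in\mathcal X(k)$. Since $H^3(k,\mu_\infty)=0$, the $\mu_\infty$-trivializations of $\tau(y)$ form a $\mathrm{Br}(k)$-torsor. Pushing it out by the invariant gives a $\mathrm U(1)$-torsor $\mathcal L(y)$, functorial in $y$. There are also $\mu_2$-trivializations; for $k=\mathbb R$ this follows from the connectedness of the real points of a simply connected group. They reduce $\mathcal L(y)$ to a $\{\pm1\}$-torsor. These torsors have the following properties.

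- A trivialization at a point extends to an étale neighbourhood. So $\mathcal L$ is a local system on the $k$-points of any variety mapping to $\mathcal X$, and an algebraic trivialization gives a locally constant section.
- For almost all $v$, the torsor $\mathcal L(y)$ has a canonical point when $y$ is integral, because $\mathcal O_v$ has cohomological dimension $1$.
- For $y\in\mathcal X(F)$, the product $\bigotimes_v\mathcal L_v(y)$ has a canonical point. It is given by any global trivialization, by the reciprocity law for $\mathrm{Br}(F)$.

With the product (2.1), the $\{\pm1\}$-torsors form a central extension $\tilde G(k)$, on which $\bar G(k)$ acts by automorphisms. On $G(k)$ this action is conjugation, because $H^2(G\times G,1;\mu_2)=0$. We also get the adelic cover and its splitting over $G(F)$. This is Deligne's construction [De] of the metaplectic double cover. It makes sense for every absolutely almost simple simply connected group.

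Test functions are genuine, smooth and compactly supported. We extend them to $\mathcal L$ by $f(z\tilde\gamma)=z^{-1}f(\tilde\gamma)$. We write $\operatorname{Exp}X$ for the square of either lift of $\exp(X/2)$. This lift of $\exp$ is continuous and equivariant.

### 2.2. Trivializations along stable classes

Let $\chi:G^*\to\mathfrak c=T/W$ be the Steinberg map; we use the same letter for inner forms. Since type $A_{2r}$ is excluded, $\chi$ has a section $s$ over $F$ with values in regular elements [St, §9]. Geometrically $\mathfrak c$ is an affine space, and $H^3(F,\mu_\infty)=0$. We may thus fix a $\mu_\infty$-trivialization $\tilde s$ of $s^*\tau$. Both $s$ and $\tilde s$ are integral at almost all places. For $a$ in the regular semisimple locus $\mathfrak c^{\rm rs}$, let $S_a\subset G^*$ be the centralizer of $s(a)$. The fibre of $\mathcal X$ over $a$ is $B\bar S_a$.

For a maximal torus $S\subset G^*$ there is a map $S\times B\bar S\to\mathcal X$. Define a sheaf $\mathcal K_S$ on $S$ as follows. Its sections over $U$ are the $\mu_\infty$-trivializations of
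$$\tau|_{U\times B\bar S}-\tau|_U$$
that are the identity at the base point of $B\bar S$. By (3), it is a torsor under $X^*(\bar S)\otimes\mathbb Q/\mathbb Z$. Using $\mu_N$, with $N$ even, gives a subsheaf $\mathcal K_S[N]$.

An $\bar S$-torsor $\xi$ over $k$ twists $\gamma\in S(k)$ into an element $\gamma_\xi$ of an inner form. A point $x\in\mathcal K_S(k)$ above $\gamma$ gives an isomorphism $x:\mathcal L(\gamma)\to\mathcal L(\gamma_\xi)$. For Galois-invariant $\kappa\in X^*(\bar S)\otimes\mathbb Q/\mathbb Z$, these isomorphisms satisfy
$$x+\kappa=\langle\kappa,\xi\rangle\,x,\tag{2.2}$$
where the bracket is the Tate–Nakayama pairing, with its sign fixed by this formula.

Brauer classes on $U$ vanish étale locally. So $\mathcal K_S$ is also the sheaf associated with the trivializations of $\tau|_{U\times B\bar S}$, a description that involves no base point. In the same way $\mathcal X\to\mathfrak c$ defines a sheaf $\mathcal K$ on $\mathfrak c^{\rm rs}$. It is the quotient by $W$ of the regular part of $\mathcal K_T$, and its fibre $\mathcal K_a$ is the fibre of $\mathcal K_{S_a}$ at $s(a)$. For $x\in\mathcal K_a(k)$ and $\gamma\in G(k)$ with $\chi(\gamma)=a$, we write
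$$x(\gamma)\in\mathcal L(\gamma)$$
for the image of $\tilde s(a)$ under $x$. This lift is $\bar G(k)$-equivariant.

**Proposition 2.2.1.** *There is a $W$-equivariant isomorphism over $F$*
$$\mathcal K_T\simeq\big(T\times(\Lambda\otimes\mathbb Q/\mathbb Z)\big)/T[2],$$
*under which $[t,\kappa]$ lies above $t^2$. Here $T[2]=\frac12\Lambda/\Lambda$ acts on both factors by translation.*

*Proof.* The torsor $\mathcal K_T$ is induced from $\mathcal K_T[2]$. The geometric class of the latter is the component of $\tau$ in $H^1(T)\otimes H^2(B\bar T)$.

Compute over $\mathbb C$ with integral coefficients. On $[G^*/G^*]$, the generator of the relative $H^3$ is the transgression of the invariant quadratic form taking the value $1$ on coroots. Its component in $H^1(T)\otimes H^2(BT)$ is therefore the associated bilinear form. Since $X^*(\bar T)\to X^*(T)$ is injective, the component we want is the isomorphism $\Lambda\to X^*(\bar T)$, reduced modulo $2$. This is also the class of the squaring map $T\to T$.

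Both torsors have a $W$-fixed rational point above $1$; for $\mathcal K_T[2]$ it comes from the trivialization along the unit section. An isomorphism of pointed torsors over a connected base is unique. Hence it is rational and $W$-equivariant. ∎

### 2.3. Endoscopic spaces

Let $C\subset\Lambda\otimes\mathbb Q$ be the closed fundamental alcove. It is a Galois-stable fundamental domain for $\Lambda\rtimes W$. For $u\in C$, the roots with $\alpha(u)\in\mathbb Z$ define a connected reductive subgroup $H_u\supset T$ of $G^*$. Its Weyl group $W_u$ is the stabilizer of $u$ modulo $\Lambda$. If $u$ is Galois-fixed, then $H_u$ is quasi-split over $F$.

The element $u$ is a cocharacter of the adjoint group of $H_u$. Put
$$H_u^+=H_u\rtimes_u\mathbb G_m,\qquad H_u^\sharp=H_u\times\{-1\}\subset H_u^+.$$
A root $\alpha$ takes the value $(-1)^{\alpha(u)}\alpha(t)$ on $(t,-1)$. We call $\delta\in H_u^\sharp$ *$G$-regular* if it is geometrically conjugate to some $(t,-1)$ with $t^2$ regular in $G^*$. Such an element is strongly regular in $H_u^+$.

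**Proposition 2.3.1.** *The maps $(t,-1)\mapsto[t,u/2]$ identify $\mathcal K(F)$ with the disjoint union, over Galois-fixed $u\in C$, of the sets of $G$-regular stable classes in $H_u^\sharp(F)$. The points $(a,x)$ with $S_a$ anisotropic correspond to the elliptic classes with $u$ in the set $\mathcal E$ of vertices of $C^{\rm Gal}$.*

*Proof.* Every $W$-orbit in $\mathcal K_T$ meets the fibre of $[t,\kappa]\mapsto2\kappa$ over exactly one $u\in C$. That fibre is $\{[t,u/2]\}\simeq T$, and its stabilizer is $W_u$. For a root $\alpha$ of $H_u$,
$$r_\alpha[t,u/2]=\big[\,t\cdot\alpha^\vee\big((-1)^{\alpha(u)}\alpha(t)\big)^{-1},\,u/2\,\big].\tag{2.3}$$
This is the action of $r_\alpha$ on $(t,-1)$ in $H_u^+$.

A rational point of $\mathcal K$ has $u$ Galois-fixed. A strongly regular class defined over the ground field has a rational point, because $H_u^+$ is quasi-split [Ko82]. Finally, the centralizer of $\delta$ in $H_u$ is isomorphic to $S_a$, and the centre of $H_u$ is anisotropic exactly when $u$ is a vertex of $C^{\rm Gal}$. ∎

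From now on we fix an even integer $N$ with $Nu/2\in\Lambda$ for all $u\in\mathcal E$.

## 3. Transfer of orbital integrals

Fix $u\in\mathcal E$ and $k=F_v$, and write $H=H_u$. A $G$-regular $\delta\in H^\sharp(k)$ determines a point $(a,x)\in\mathcal K(k)$. For a test function $f$ on $\tilde G(k)$, put
$$J(\delta,f)=|D^G(a)|^{1/2}\int_{\{\gamma\in G(k):\,\chi(\gamma)=a\}}f(x(\gamma))\,d\gamma.$$
Each $\bar G(k)$-orbit carries the quotient measure on $\bar S_a(k)\backslash\bar G(k)$.

### 3.1. Results on Lie algebras

Let $M_1$ be a quasi-split connected reductive $k$-group, and let $M_1'$ be its twist by an $M_1$-torsor $E$. Let $(H_1,\kappa)$ be an endoscopic datum with $\kappa$ Galois-invariant. For an $M_1$-regular $Y\in\mathfrak h_1(k)$, let $X$ be the corresponding element of a fixed Kostant section. If $X'\in\mathfrak m_1'(k)$ is geometrically conjugate to $X$, the transporter from $X$ to $X'$ in $E$ is a torsor $\operatorname{inv}(X,X')$ under the centralizer of $X$. Put
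$$O^\kappa(Y,\phi)=|D(X)|^{1/2}\int\langle\kappa,\operatorname{inv}(X,X')\rangle^{-1}\phi(X')\,dX'.$$

**Theorem 3.1.1.**

1. *For $\phi\in C_c^\infty(\mathfrak m_1'(k))$, the function $O^\kappa(\cdot,\phi)$ coincides near $0$ with a stable orbital integral on $\mathfrak h_1(k)$.*
2. *Suppose that $k$ is non-archimedean, with residue characteristic large in terms of the root datum. Suppose that $M_1$ is reductive over $\mathcal O$, that the Kostant section is integral, and that $E$ is trivial. Then $O^\kappa(Y,1_{\mathfrak m_1(\mathcal O)})$ equals $SO(Y,1_{\mathfrak h_1(\mathcal O)})$ if $H_1$ is unramified, and $0$ otherwise.*

The weight in $O^\kappa$ is a Langlands–Shelstad transfer factor, by [Ko99, Theorem 5.1] and [Ka, Lemma 2.2.1]. Thus (1) is the transfer theorem: see [Wa97] and [Ng] in the $p$-adic case, and use [Sh] with the exponential map in the real case. The unramified case of (2) is the fundamental lemma [Ng, Wa06]. When $H_1$ is ramified, $M_{1,\rm ad}(\mathcal O)$ acts on the weight by a nontrivial character and the integral vanishes, as in [Ko86, Proposition 7.5].

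### 3.2. Results on the group: semisimple descent

Let $\delta$ be $G$-regular, with image $(a,x)$ and centralizer $S\subset H$. Over the algebraic closure, conjugate $\delta$ to $(t,-1)$ and $s(a)$ to $t^2$. This gives an isomorphism $j:S\to S_a$, and it transports $y\mapsto[yt,u/2]$ to a map
$$\varphi:S\to\mathcal K_{S_a}[N].$$
Both are independent of the choices, hence defined over $k$. We have $\varphi(1)=x$, and $\varphi(y)$ lies above $j(y)^2s(a)$.

Let $Y\in\operatorname{Lie}S(k)$ be such that $\exp(Y/N^2)$ is defined. Put
$$\delta_0=\exp(-Y)\delta,\qquad X=2\,dj(Y),\qquad\sigma=s(a)\exp(-X),\qquad x_0=\varphi(\exp(-Y)).$$
Thus $x_0$ lies above $\sigma$.

**Lemma 3.2.1.** *For every $\bar S_a$-torsor $\xi$ and every $\tilde\sigma\in\mathcal L(\sigma)$,*
$$x(\tilde\sigma\operatorname{Exp}X)=x_0(\tilde\sigma)\operatorname{Exp}X_\xi.$$

*Proof.* Consider on $S$ the cocycle
$$\theta(y)=\tau\big(\sigma_\xi\,j(y)_\xi^2\big)-\tau\big(\sigma j(y)^2\big).$$
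It has two $\mu_N$-trivializations. The first is $\varphi(y\exp(-Y))$. For the second, use (2.1) and $2\tau=0$ to identify $\theta$ with the constant cocycle $\theta(1)$, which is trivialized by $x_0$. At $y=\exp Y$ they give the two sides of the formula.

They agree at $y=1$, so their difference lies in $H^2(S,1;\mu_N)$. The $N$-th power map kills the geometric $H^1$ and $H^2$ of $S$. By the Hochschild–Serre spectral sequence, the $N^2$-th power map kills $H^2(S,1;\mu_N)$. Since $\exp Y$ is an $N^2$-th power in $S(k)$, the difference vanishes there. ∎

Let $M$ be the centralizer of $\sigma$ in $G^*$. It is connected, since $G^*$ is simply connected. Let $H_0$ be the connected centralizer of $\delta_0$ in $H$. The point $\sigma$ gives a map $B\bar M\to\mathcal X$, and hence a cocycle $\tau_\sigma=\tau|_{B\bar M}-\tau(\sigma)$. Trivializations of $\tau_\sigma$ are required to be the identity at the base point.

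**Lemma 3.2.2.**

1. *Given $\xi$, there is a surjection $M_1\to\bar M$ of connected reductive groups, with kernel a central torus, such that the $\bar M$-torsor induced by $\xi$ lifts to an $M_1$-torsor $E$, and $\tau_\sigma$ has a trivialization $x_1$ on $BM_1$.*
2. *For any such surjection and trivialization, let $S_1\subset M_1$ be the inverse image of $\bar S_a$, and put*
$$\kappa=x_0-x_1\in\big(X^*(S_1)\otimes\mathbb Q/\mathbb Z\big)^{\rm Gal}.$$
*A root $\alpha$ of $M$ satisfies $\langle\kappa,\alpha^\vee\rangle=0$ if and only if it corresponds under $j$ to a root of $H_0$. All roots of $H_0$ arise in this way.*

*Proof.* (1) Take $M_1=M_{\rm sc}\rtimes\bar S_a$, mapping to $\bar M$ by multiplication. The kernel is central and isomorphic to a maximal torus of $M_{\rm sc}$. Let $E$ be induced from $\xi$. The fibres of $BM_1\to B\bar S_a$ are forms of $BM_{\rm sc}$. By fact (2) of §2.1, restriction to the section $B\bar S_a$ is bijective on cohomology in degrees $\le3$. Hence $x_0$ extends to $BM_1$.

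(2) Conjugate to $T$, so that $\delta_0=(t_0,-1)$, $\sigma=t_0^2$ and $x_0=[t_0,u/2]$. The reflection $r_\alpha$ fixes $x_1$. The root $\alpha$ is primitive in $X^*(\bar T)$, which is a direct summand of $X^*(S_1)$. Therefore $\langle\kappa,\alpha^\vee\rangle=0$ if and only if $r_\alpha$ fixes $x_0$. By (2.3), this means that $\alpha(u)\in\mathbb Z$ and $(-1)^{\alpha(u)}\alpha(t_0)=1$. These conditions define the roots of $H_0$, and they imply $\alpha(\sigma)=1$. ∎

**Theorem 3.2.3.** *For every test function $f$ on $\tilde G(k)$ there is $f^u\in C_c^\infty(H^\sharp(k))$ such that $SO(\delta,f^u)=J(\delta,f)$ for all $G$-regular $\delta$.*

*Proof.* **Step 1.** The function $J(\cdot,f)$ is stably invariant. It has bounded support modulo conjugation, since $(t,-1)\mapsto\chi(t^2)$ is finite. For such functions, being a stable orbital integral is a local property, which can be checked by descent [LS, §2.2], [MW, I.4.8]. So we fix a semisimple $\delta_0\in H^\sharp(k)$ whose connected centralizer $H_0$ is quasi-split. We must show that
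$$Y\mapsto J(\exp(Y)\delta_0,f)$$
is a stable orbital integral on $\mathfrak h_0(k)$ near $0$.

**Step 2.** Let $a_0\in\mathfrak c(k)$ be the image of $\delta_0$, and write the Jordan decomposition as $s(a_0)=\sigma\exp n$. Then $n$ is regular nilpotent in the Lie algebra of the centralizer $M$ of $\sigma$. In particular $M$ is quasi-split. Take a Kostant section $\mathfrak s\subset\mathfrak m$ through $n$.

The map $\bar G^*\times\mathfrak s\to G^*$, $(g,X)\mapsto g\sigma\exp(X)g^{-1}$, is submersive at $(1,n)$. So for $a$ near $a_0$ we can write $s(a)=g(a)\sigma\exp(X(a))g(a)^{-1}$, with $g$ and $X$ continuous. Since $\tilde s$ is locally constant, the same conjugation takes $\tilde s(a)$ to $\tilde\sigma\operatorname{Exp}X(a)$, for a fixed $\tilde\sigma\in\mathcal L(\sigma)$. We replace $s(a)$ by this conjugate.

Fix geometric conjugations taking $\delta_0$ to $(t_0,-1)$ and $\sigma$ to $t_0^2$. Let $\delta=\exp(Y)\delta_0$, with $Y$ small. The elements $\sigma$ and $s(a)\exp(-2\,dj(Y))$ of $S_a$ are both geometrically conjugate to $t_0^2$, and their quotient has eigenvalues close to $1$. The orbit $Wt_0^2$ is finite, so they are equal. Thus $X(a)=2\,dj(Y)$, and the notation agrees with that of the lemmas. It also follows that the conjugations defining $j$ can be taken to differ from the fixed ones by elements of $H_0$ and of $M$.

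**Step 3.** Each $\gamma\in G(k)$ above $a$ is uniquely $\sigma'\exp X'$, with $(\sigma',X')$ geometrically conjugate to $(\sigma,X)$. There are finitely many $\bar G(k)$-classes of $\sigma'$. Fix one $\sigma'$ that occurs, with centralizer $M'$, and fix a lift $\tilde\sigma'$. Apply Lemma 3.2.2(1) to one pair $(Y,X')$ for which it occurs. We keep the resulting $M_1,E,x_1$ for all $Y$.

For each $Y$ we get an element $\kappa=x_0-x_1$. By the last sentence of Step 2, its transport to $T$ does not depend on $Y$. Since $j$ is rational, the Galois action fixing $\kappa$ agrees with that of $H_0$ modulo the Weyl group of $H_0$. By Lemma 3.2.2(2) we obtain a single endoscopic datum $(H_1,\kappa)$ of $M_1$. If $\mathfrak z$ is the Lie algebra of the kernel of $M_1\to\bar M$, then
$$\mathfrak m_1\simeq\mathfrak m\oplus\mathfrak z,\qquad\mathfrak h_1\simeq\mathfrak h_0\oplus\mathfrak z,$$
and $2Y$ corresponds to $X$.

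The torsor $\operatorname{inv}(X,X')$ induces $E$. So Lemma 3.2.1 and (2.2) give
$$x(\sigma'\exp X')=c\,\langle\kappa,\operatorname{inv}(X,X')\rangle\,\tilde\sigma'\operatorname{Exp}X'.\tag{3.1}$$
The constant $c$ is defined by evaluating $x_1$ on $E$, that is, by $x_1(\tilde\sigma)=c\,\tilde\sigma'$. It is independent of $Y$ and $X'$.

**Step 4.** By Harish-Chandra's compactness lemma, the elements $g$ such that $g^{-1}\sigma'\exp(X')g$ lies in the support of $f$, for some $X'$ with small invariants, form a relatively compact set modulo $\bar M'(k)$. Choose $\beta\in C_c^\infty(\bar G(k))$ whose integral over each coset in this set is $1$. Put
$$\phi(X')=\int_{\bar G(k)}\beta(g)\,f\big(g^{-1}\tilde\sigma'\operatorname{Exp}(X')\,g\big)\,dg.$$
This is semisimple descent, as in [Li12, §4.2]. Multiply $\phi$ by an invariant cutoff and by the smooth invariant function $|D^G(\sigma'\exp X')/D^{\mathfrak m'}(X')|^{1/2}$. Then extend it to $\mathfrak m'\oplus\mathfrak z$.

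By (3.1), the contribution of $\sigma'$ to $J(\delta,f)$ is $c^{-1}O^\kappa(2Y,\phi)$. Theorem 3.1.1(1) finishes the proof. ∎

### 3.3. The unramified case

**Theorem 3.3.1.** *For almost all $v$, if $f$ is the unit of the genuine spherical Hecke algebra, one may take $f^u=1_{H^\sharp(\mathcal O_v)}$.*

*Proof.* We may assume that $G=G^*$ over $\mathcal O=\mathcal O_v$, that all our data are integral, and that the residue characteristic $p$ is large and unramified in $F$.

We use the following form of Kazhdan's lemma. Let $L$ be reductive over $\mathcal O$, and let $z\in L(\mathcal O)$ have finite order prime to $p$. Its connected centralizer $L_z$ is reductive over $\mathcal O$, and the orbit map $L/L_z\to L$ is finite [Ko86, §7]. So a $k$-point of $L/L_z$ with integral image is integral. By Lang's theorem it comes from $L(\mathcal O)$. Consequently, for topologically nilpotent $Z\in\mathfrak l_z(\mathcal O)$, an invariant integral over the integral points of the stable class of a strongly regular $z\exp Z$ equals the corresponding integral over the integral points of the stable class of $Z$ in $\mathfrak l_z$.

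If $\delta$ is not a compact element, both sides vanish. Otherwise write its topological Jordan decomposition as $\delta=\exp(Y)\delta_0$. Then $s(a)=\sigma\exp X$ is that of $s(a)\in G(\mathcal O)$. The integral lift of $\sigma\exp X'$ is $\tilde\sigma\operatorname{Exp}X'$, where $\tilde\sigma$ is the integral lift of $\sigma$. In particular $\tilde s(a)=\tilde\sigma\operatorname{Exp}X$.

Apply (3.1) with $\sigma'=\sigma$ and $E$ trivial, so that $c=1$. Kazhdan's lemma gives
$$J(\delta,f)=O^\kappa(2Y,1_{\mathfrak m(\mathcal O)}),$$
with base point $X$. We may restrict $\kappa$ to $M_{\rm sc}$ here, and treat the centre of $\mathfrak m$ separately. The reduction of $s(a)$ is regular, hence so is that of $X$. Thus $X$ lies in an $M_{\rm ad}(\mathcal O)$-conjugate of an integral Kostant section. Isogenies of degree prime to $p$ change neither the lattices nor the measures. By Theorem 3.1.1(2),
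$$J(\delta,f)=\begin{cases}SO(Y,1_{\mathfrak h_0^*(\mathcal O)})&\text{if the quasi-split form }H_0^*\text{ of }H_0\text{ is unramified},\\0&\text{otherwise.}\end{cases}$$

If the stable class of $\delta$ meets $H^\sharp(\mathcal O)$, then $H_0^*$ is unramified. Kazhdan's lemma for $H^+$ then gives the same value for $SO(\delta,1_{H^\sharp(\mathcal O)})$.

It remains to see that the class does meet $H^\sharp(\mathcal O)$ when $H_0^*$ is unramified. Conjugate $\delta$ to $T\times\{-1\}$, and let $w\in W_u$ be the value of the resulting Galois cocycle at a Frobenius element. By Lang's theorem, the unramified torus of type $w$ embeds in $H^+$ over $\mathcal O$. This gives an integral conjugate $\delta_0'$ of $\delta_0$ with connected centralizer $H_0^*$. The invariants of $Y$ are integral, so they lift to a point $Y'$ of an integral Kostant section of $\mathfrak h_0^*$. Then $\exp(Y')\delta_0'$ is integral and stably conjugate to $\delta$. ∎

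## 4. Interlude: real groups

In this section groups are real reductive groups or finite central covers of them, and $K$ denotes a maximal compact subgroup.

### 4.1. Growth of eigendistributions

For a semisimple $\gamma$, let $\ell(\gamma)$ be the norm of the logarithm of its hyperbolic part. An invariant eigendistribution $\Theta$ is a locally integrable function. Put
$$e(\Theta)=\inf\big\{R\ge0:\ |D|^{1/2}|\Theta|\,e^{-R\ell}\text{ is bounded}\big\}.$$
We use the same notation on $H^\sharp$.

**Lemma 4.1.1.**

1. *For irreducible $\pi$, one has $e(\Theta_\pi)\le\|\nu(\pi)\|$.*
2. *Let $h\in C_c^\infty$ be $K$-finite. Every irreducible subquotient $\pi$ of the Harish-Chandra module generated by the function $\Theta*h$ satisfies $\|\nu(\pi)\|\le e(\Theta)$.*
3. *If $\Theta=\sum c_\pi\Theta_\pi$ is a virtual character, then $\|\nu(\pi)\|\le e(\Theta)$ whenever $c_\pi\ne0$.*

*Proof.* (1) The character $\Theta_\pi$ is a combination of standard characters whose exponents have norm at most $\|\nu(\pi)\|$ [BW, IV.4.13]. Apply the induced character formula, and the boundedness of normalized tempered characters.

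(2) Let $|g|$ be the distance from the origin in the symmetric space, and let $\Xi$ be Harish-Chandra's function. The normalized orbital integrals of $\Xi(g)(1+|g|)^{-d}$ are bounded for large $d$ [HC], and $|g^{-1}\gamma g|\ge\ell(\gamma)$. Weyl's integration formula then gives
$$\int|\Theta(g)|\,\Xi(g)\,e^{-R|g|}\,dg<\infty\qquad\text{for }R>e(\Theta).$$
The same holds for $\Theta*h$ and all its derivatives. This function is $K$-finite and has an infinitesimal character, so it generates a module of finite length.

By the theory of asymptotic expansions [CM], the $\rho$-normalized exponents $\eta$ of that module, and hence of its subquotients, satisfy $\operatorname{Re}\eta(Z)\le e(\Theta)\|Z\|$ on the closed positive chamber. Take the exponent that defines the Langlands data of $\pi$, and $Z=\nu(\pi)$.

(3) Choose $h$ so that $\Theta*h$ is a nonzero matrix coefficient of $\pi$ alone. This is possible by the Jacobson density theorem. Now apply (2). ∎

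We shall also need multipliers [Ar83, Dl]. Let $\mathfrak t_{\mathbb R}$ be the real form of a Cartan subalgebra on which the algebraic characters are real. For $\alpha\in C_c^\infty(\mathfrak t_{\mathbb R})^W$ and $K$-finite $f$, there is a $K$-finite $f_\alpha$ such that
$$\Theta(f_\alpha)=\hat\alpha(\lambda)\,\Theta(f)\tag{4.1}$$
for every invariant eigendistribution with infinitesimal character $\lambda$.

The cited theorems give the corresponding operator identity on principal series. Every Harish-Chandra module is a subquotient of a sum of derivatives of principal series [DS]. On it, $f_\alpha$ therefore acts as $zf$, for any $z\in Z(\mathfrak g)$ that agrees with $\hat\alpha$ to high order at the infinitesimal characters involved. The $K$-finite components of $\Theta$ are matrix coefficients of such modules, and (4.1) follows.

Call $\lambda$ *Hermitian* if its complex conjugate lies in $W\theta\lambda$, where $\theta$ is the Cartan involution. Infinitesimal characters of unitary representations are Hermitian.

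**Lemma 4.1.2.** *Let $(c_\lambda)$ be an absolutely summable family indexed by Hermitian infinitesimal characters with bounded real parts. If $\sum c_\lambda\hat\alpha(\lambda)=0$ for all $\alpha$, then all $c_\lambda$ vanish.*

*Proof.* On the Hermitian points of a tube, the functions $\hat\alpha$ form an algebra that is stable under complex conjugation. They vanish at infinity, separate points, and have no common zero. Apply the Stone–Weierstrass theorem. ∎

### 4.2. Unitary representations

We recall the theorem of Davis and Mason-Brown [DM, Theorem 1.1]. *Let $\pi$ be irreducible and unitary, with real dominant infinitesimal character $\lambda$. If $\langle\lambda,\alpha^\vee\rangle>1$ for some simple root, then $\pi$ is cohomologically induced, in the weakly good range, from an irreducible unitary representation $\pi_L$ of a proper Levi subgroup.*

**Proposition 4.2.1.** *If $\pi$ is irreducible and unitary with infinitesimal character $\lambda$, then $\|\nu(\pi)\|\le\|p_1(\operatorname{Re}\lambda)\|$.*

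*Proof.* Passing to a subsystem of roots can only decrease the right-hand side. The representation $\pi$ is unitarily induced from a unitary twist of a unitary representation with real infinitesimal character [Kn, Theorem 16.10]. This induction changes neither $\nu$ nor $\operatorname{Re}\lambda$. So we may assume that $\lambda$ is real and dominant, and argue by induction on the dimension.

Suppose that all simple roots satisfy $\langle\lambda,\alpha^\vee\rangle\le1$. Then $p_1(\lambda)$ is the projection of $\lambda$ onto the span of all roots. The vector $\nu(\pi)$ is an orthogonal projection of a conjugate of $\lambda$, and it lies in that span because the central character is unitary. The inequality follows.

Otherwise apply the theorem. In the weakly good range, cohomological induction is exact and takes a standard module to a limit standard module with the same continuous parameter [KV, Chapter XI]. Hence $\|\nu(\pi)\|\le\|\nu(\pi_L)\|$. The infinitesimal character of $\pi_L$ differs from $\lambda$ by a vector orthogonal to the roots of $L$. The induction hypothesis now applies. ∎

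### 4.3. The archimedean transfer

**Lemma 4.3.1.** *Let $v$ be archimedean.*

1. *Let $\Theta$ be a stable eigendistribution on $H^\sharp(F_v)$ with infinitesimal character $\mu$. Then $\Theta^G:f\mapsto\Theta(f^u)$ is an invariant eigendistribution on $\tilde G(F_v)$ with infinitesimal character $\mu/2$, and $e(\Theta^G)\le e(\Theta)/2$.*
2. *If $f$ is $K$-finite, then $f^u$ can be chosen $K$-finite.*

*Proof.* (1) By Weyl's integration formula, $\Theta(f^u)$ is a sum of integrals of $|D^H|^{1/2}\Theta(\delta)J(\delta,f)$ over Cartan subsets. On each of them the squaring map is a finite covering of its image, and it doubles $\ell$. So $\Theta^G$ is given by an invariant function with the stated growth.

Locally on the $G$-regular set, $J(\delta,f)$ is a constant linear combination of normalized orbital integrals of $f$ at the square of $\delta$. The centre of the enveloping algebra acts on these through its constant-coefficient radial parts. Hence a transfer of $zf$ is $z^Hf^u$, where $z^H(\mu)=z(\mu/2)$. This gives the infinitesimal character.

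(2) Let $\Theta$ be the restriction of a stable tempered character of $H^+(F_v)$, with $\Theta(f^u)\neq0$. Then $e(\Theta^G)=0$. By Lemma 4.1.1(2), there is a tempered representation with infinitesimal character $\mu/2$ containing a $K$-type from a finite set determined by $f$. Therefore $\operatorname{Re}\mu$ is bounded in terms of $f$.

Extend $f^u$ to $H^+(F_v)$ by a $K$-finite function in the central direction. Only finitely many families of stable tempered characters are nonzero on the extension. By the stable trace Paley–Wiener theorem ([CD], [MW, IV.2–3]), some $K$-finite function has the same stable tempered characters, and hence the same stable orbital integrals. Restrict it to $H^\sharp$. ∎

## 5. The trace formula

### 5.1. The geometric side

Assume that $G$ is anisotropic. Let $f=\bigotimes f_v$ be a test function on $\tilde G(\mathbb A)$ that is supported on regular semisimple elements at a finite place $v_0$. Put
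$$I(f)=\int_{\bar G(F)\backslash\bar G(\mathbb A)}\ \sum_{\gamma\in G(F)}f(g^{-1}\gamma g)\,dg.$$
Theorems 3.2.3 and 3.3.1 provide adelic transfers $f^u$. After multiplying $f^u_{v_0}$ by a stably invariant cutoff, we may assume that it is supported on $G$-regular elements. For a function $h$ on $H_u^\sharp(\mathbb A)$, put
$$ST^u(h)=\sum_\delta SO(\delta,h),$$
the sum being over the strongly regular elliptic stable classes in $H_u^\sharp(F)$.

**Theorem 5.1.1.** *One has $I(f)=\sum_{u\in\mathcal E}ST^u(f^u)$.*

*Proof.* Only finitely many $a\in\mathfrak c^{\rm rs}(F)$ contribute to either side, and for these $S_a$ is anisotropic. Fix one. Write $\bar S=\bar S_a$ and $X^*=X^*(\bar S)$.

The $\bar G(F)$-classes above $a$ correspond to the elements $\xi\in H^1(F,\bar S)$ that induce the inner twist $G$. By the Hasse principle for adjoint groups, this is a local condition on $\xi$.

Let $c\in H^1(F,X^*\otimes\mathbb Q/\mathbb Z)=H^2(F,X^*)$ be the class of the torsor $\mathcal K_a$. With coefficients in $\mathbb G_m$, the restriction of $\tau$ to $B\bar S$ is, up to sign, the cocycle $\xi\mapsto c\cup\xi$. We distinguish three cases.

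*Suppose that $c_v\neq0$ for some $v$.* The centralizer $\bar S(F_v)$ acts on $\mathcal L_v(\gamma_\xi)$ by the character $t\mapsto\operatorname{inv}_v(c\cup t)$. This character is nontrivial by local duality. The integral over $\bar S(F)\backslash\bar S(\mathbb A)$ vanishes, so $a$ contributes nothing to $I(f)$.

*Suppose that $c$ is nonzero but locally trivial.* Let $\eta$ be a cocycle representing a class in $\ker^1(F,\bar S)$, with $\eta=dt_v$ locally. The $t_v$ define an adelic conjugation from $\gamma_\xi$ to $\gamma_{\xi+\eta}$. Choose a global cochain $b$ with $db=c\cup\eta$. A global trivialization at $\xi+\eta$ is obtained from one at $\xi$ by adding $b$, whereas the local conjugation adds $c\cup t_v$. The two lifts therefore differ by
$$\sum_v\operatorname{inv}_v(b-c\cup t_v).$$
Up to sign, this is the Poitou–Tate pairing of $c$ and $\eta$, which is nondegenerate [Mi, I.4]. The sum over $\eta$ vanishes, and again $a$ contributes nothing.

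In both cases $\mathcal K_a(F)$ is empty, so $a$ does not occur on the right-hand side either.

*Suppose that $c=0$.* Choose $x\in\mathcal K_a(F)$. The rational lift of $\gamma_\xi$ is $\bigotimes_vx(\gamma_\xi)$. For $\xi_v\in H^1(F_v,\bar S)$, let $\phi_v(\xi_v)$ be the normalized orbital integral of $f_v$ at $x(\gamma_{\xi_v})$ if $\xi_v$ induces the inner twist $G$, and $0$ otherwise. The contribution of $a$ is
$$\operatorname{vol}\big(\bar S(F)\backslash\bar S(\mathbb A)\big)\sum_{\xi\in H^1(F,\bar S)}\prod_v\phi_v(\xi_v).$$

Let $A=(X^*\otimes\mathbb Q/\mathbb Z)^{\rm Gal}=H^1(F,X^*)$. By Ono's formula, the volume is $|A|/|\ker^1(F,\bar S)|$. The image of $H^1(F,\bar S)$ in $\bigoplus_vH^1(F_v,\bar S)$ is the annihilator of $A$. Fourier inversion on $A$ and (2.2) turn the contribution into
$$\sum_{\kappa\in A}\prod_v\sum_{\xi_v}\langle\kappa,\xi_v\rangle^{-1}\phi_v(\xi_v)=\sum_{x'\in\mathcal K_a(F)}\prod_vJ(\delta_{x'},f_v).$$
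Here $\delta_{x'}$ is the stable class given by Proposition 2.3.1. Summing over $a$ proves the theorem. ∎

### 5.2. The spectral side

Call a function *cuspidal* if its stable orbital integrals vanish on non-elliptic elements.

**Proposition 5.2.1.** *Let $h=\bigotimes h_v$ be a $K$-finite function on $H_u^\sharp(\mathbb A)$ that is cuspidal at two places and supported on strongly regular elements at a finite place. There is an absolutely convergent expansion*
$$ST^u(h)=\sum_\mu S^u_\mu(h)$$
*over Hermitian infinitesimal characters $\mu$ of $H_u(F_\infty)$, with real parts bounded in terms of $h$. For archimedean $v$ and fixed $h^v$, the functional $h_v\mapsto S^u_\mu(h)$ is given by a stable eigendistribution $\Theta$ with infinitesimal character $\mu_v$, and*
$$e(\Theta)\le\|p_1(\operatorname{Re}\mu_v)\|.$$

*Proof.* The split centre of $H_u^+$ is isogenous to $\mathbb G_m$. Extend $h$ to $H_u^+(\mathbb A)$, using fixed functions on this centre at finitely many places and the unit elsewhere. This preserves the three hypotheses. By shrinking the support at one finite place, we arrange that all rational elements of the support lie in $H_u^\sharp$. Up to a constant, $ST^u(h)$ is then the stable regular elliptic trace of $H_u^+$.

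For a quasi-split connected group $L$, we use the simple stable trace formula, as in [Ar96, §7]. We recall its construction, because we need to follow the growth of the terms. For functions satisfying our hypotheses, the following hold.

- The regular elliptic part of the trace formula equals its discrete part [Ar88, Theorem 7.1]. The latter is an absolutely convergent combination of unitary characters, integrated over the split centre [FLM].
- The regular elliptic part is a finite linear combination of the stable regular elliptic traces of the elliptic endoscopic groups $L'$, evaluated at the transfers [La, Ko86]. The group $L$ occurs with nonzero coefficient. Where needed, $L'$ is replaced by a $z$-extension with a unitary central character.
- Transfer preserves the hypotheses.

By induction on $\dim L_{\rm der}$, the stable trace of $L$ is an absolutely convergent combination of unitary characters of $L$ and of its iterated endoscopic groups, evaluated at iterated transfers. Group the terms according to the infinitesimal character they determine for $L$. The real parts are bounded, because the functions are $K$-finite.

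Each group of terms is stable. Indeed, if the stable orbital integrals of $h_v$ vanish, this remains true after applying a multiplier, and Lemma 4.1.2 applies. At an archimedean place where only cuspidal functions are allowed, the resulting functional is a combination of stable discrete series characters.

At the other archimedean places, Proposition 4.2.1 and Lemma 4.1.1(1) bound the growth of each unitary character. The roots of $L'$ form a subsystem of those of $L$. Transfer does not change the pairings of the infinitesimal character with their coroots. Normalized transfer factors have constant absolute value. The bound therefore passes from $L'$ to $L$.

Finally, restrict to $H_u^\sharp$ and sum over the central part of the infinitesimal character. The invariant eigendistributions on $H_u^\sharp(F_v)$ with given $\mu_v$ form a finite-dimensional space, so the bound survives the summation. ∎

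### 5.3. Proof of Theorem A

The group $G$ is anisotropic. If $G(F_w)$ is compact, then $J(\delta,f_w)$ vanishes unless the centralizer of $\delta$ is anisotropic over $F_w$. So every $f^u$ is cuspidal at two places. Let $\lambda$ be the infinitesimal character of $\pi_\infty$.

**Choice of test functions.** Choose a finite place $v_0$ of odd residue characteristic where $G$ is split and where the cover and $\pi$ are unramified. Let $I_1$ be a pro-$p$ Iwahori subgroup, lifted to the cover. Let $\tilde t$ lift the value at a uniformizer of a regular dominant cocharacter. Let $U$ be a nonzero genuine $I_1$-biinvariant function supported on $\pm I_1\tilde tI_1$.

For $j\ge1$, the power $U^{*j}$ is supported on $\pm I_1\tilde t^jI_1$, which consists of regular semisimple elements. The representation $\pi_{v_0}$ embeds in an unramified principal series [Li12, §3.4]. So its Jacquet module has a nonzero vector fixed by the torus part of $I_1$. By Jacquet's lemma, $\pi_{v_0}(U)$ is not nilpotent.

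Away from $v$ and $v_0$, choose a factorizable $K$-finite function $b$ with $\pi^{v,v_0}(b)\ne0$. We take
$$f=f_v\otimes U^{*j}\otimes(b*b^*),$$
where $f_v$ is an arbitrary $K$-finite test function.

Let $R$ be the regular representation on genuine functions. The integral $I(f)$ is a positive multiple of the average of $\operatorname{tr}R(f^g)$ over $g\in\bar G(F)\backslash\bar G(\mathbb A)$. This trace is invariant under $\bar G(F)$, under the image of $G(\mathbb A)$, and under an open subgroup away from $v_0$ and $\infty$. The average is therefore a finite one, and it can be taken independent of $j$ and $f_\infty$. Thus
$$I(f)=\sum_{\pi'}m(\pi')\operatorname{tr}\pi'(f),\qquad m(\pi')\ge0,\quad m(\pi)>0,$$
where $\pi'$ runs over finitely many conjugates of the genuine automorphic spectrum.

**Separation of infinitesimal characters.** Combine Theorem 5.1.1, Lemma 4.3.1(2) and Proposition 5.2.1, and replace $f_\infty$ by $f_{\infty,\alpha}$. By Lemma 4.3.1(1) and (4.1), the term $S^u_\mu(f^u)$ is multiplied by $\hat\alpha(\mu/2)$. The point $\mu/2$ is Hermitian for $G(F_\infty)$, since $H_u$ and $G^*$ share a maximal torus. Lemma 4.1.2 gives
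$$\sum_{\lambda(\pi'_\infty)=\lambda}m(\pi')\operatorname{tr}\pi'(f)=\sum_{u\in\mathcal E}\ \sum_{\mu/2\in W\lambda}S^u_\mu(f^u).\tag{5.1}$$
Both sums are finite.

**Conclusion.** As a functional of $f_v$, the left-hand side of (5.1) is a virtual character $\Theta_j$. The coefficient of $\Theta_{\pi_v}$ in it has the form $\sum_ic_iz_i^j$. Here the $z_i$ are the eigenvalues of the operators $\pi'_{v_0}(U)$, and the $c_i$ are nonnegative and independent of $j$. The representation $\pi$ supplies a term with $c_i>0$ and $z_i\ne0$. By the Vandermonde determinant, the coefficient is nonzero for some $j\ge1$.

For this $j$, Lemma 4.1.1(3) gives $\|\nu(\pi_v)\|\le e(\Theta_j)$. On the other hand, the right-hand side of (5.1), with Proposition 5.2.1 and Lemma 4.3.1(1), gives
$$e(\Theta_j)\le\tfrac12\|p_1(2\operatorname{Re}\lambda_v)\|=\|p_{1/2}(\operatorname{Re}\lambda_v)\|.$$
Here we replaced the roots of $H_u$ by all roots of $G$, which can only increase the bound. ∎

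## 6. Applications

### 6.1. Cohomology

*Proof of Theorem B.* The space $L^2(\Gamma\backslash G(F_\infty),\varepsilon)$ embeds in the $K$-fixed genuine automorphic forms. By Matsushima's formula, $H^i(\Gamma,V\otimes\varepsilon)$ is a sum of relative Lie algebra cohomology groups of $\pi_\infty\otimes V$, with $\pi$ genuine and automorphic.

If such a group is nonzero, Wigner's lemma shows that the infinitesimal character of $\pi_\infty$ is regular and integral. Theorem A then implies that $\pi_\infty$ is tempered. A tempered representation has no cohomology in degrees with $|2i-d|>\ell_0$ [BW, III.5.1]. ∎

### 6.2. Hyperbolic manifolds

Put $\rho_k=\frac{m-1}2-k$.

*Proof of Theorem C for $m=2r-1$.* The group $G$ has type $D_r$, with $r\ge3$ and $D_3=A_3$. It is compact at two real places, so Theorem A applies. Write the roots as $\pm e_i\pm e_j$, with $e_1$ the split direction.

Let $\pi_v$ be the noncompact archimedean component of a genuine automorphic representation. It is the Langlands quotient, or a tempered constituent, of a principal series with parameter $(\sigma,z)$. Here $\sigma$ is an irreducible representation of $\mathrm{Spin}(m-1)$, and $\nu=\operatorname{Re}z=\|\nu(\pi_v)\|$. We have
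$$\operatorname{Re}\lambda_v=(\nu,\mu_2,\dots,\mu_r),$$
where the numbers $|\mu_i|$ are distinct, and are either all integers or all in $\frac12+\mathbb Z$.

We claim that $\nu\le\frac12$. Suppose that $\nu>\frac12$. Since $|\mu_i\pm\mu_j|\ge1$, the roots occurring in $p_{1/2}$ come from the indices $i$ with $\big|\nu-|\mu_i|\big|\le\frac12$. Each such index gives one root up to sign, and there are at most two such indices.

- If there is at most one, then $\|p_{1/2}(\operatorname{Re}\lambda_v)\|\le\frac1{2\sqrt2}<\nu$.
- If there are two, the corresponding $|\mu_i|$ are $\nu\pm\frac12$, so $\nu\ge1$. The projection has nonzero coordinates $\pm\frac12,\pm\frac12$, so its norm is $\frac1{\sqrt2}<\nu$.

Both cases contradict Theorem A, and the claim follows.

If $\pi_v$ contributes to $k$-forms, Frobenius reciprocity gives $\sigma=\bigwedge^j\mathbb C^{m-1}$ with $j\in\{k-1,k\}$. By Kuga's lemma, the eigenvalue is $\rho_j^2-z^2$. This number is real, hence at least $\rho_k^2-\nu^2\ge\rho_k^2-\frac14$. ∎

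*Proof of Theorem C for even $m$.* Here $G=\mathrm{Spin}(q)$, where $q$ has signature $(m,1)$ at one place and is positive definite at the others. Embed $G$ in $G'=\mathrm{Spin}(q\oplus\langle1\rangle)$. Restriction is an isomorphism on the geometric $H^3$. So the cover of $G'$ and its rational splitting restrict to those of $G$.

Shrinking $K$ only enlarges the spectrum. We may therefore assume that $K$ lies in a compact open subgroup $K'\subset G'(\mathbb A_f)$ to which its splitting extends, with $G'(F)\cap K'$ torsion-free. Let $K'_n$ be open normal subgroups of $K'$ decreasing to $1$. The congruence groups $\Gamma_n=G'(F)\cap KK'_n$ decrease to $\Gamma$, and their metaplectic signs extend $\varepsilon$.

Hence every compact subset of
$$\Gamma\backslash\mathbb H^{m+1}=\mathbb R\times(\Gamma\backslash\mathbb H^m),\qquad ds^2=dr^2+\cosh^2(r)\,ds^2_{\mathbb H^m},$$
embeds in $\Gamma_n\backslash\mathbb H^{m+1}$ for large $n$. By the odd case, the Rayleigh quotient of every compactly supported twisted $k$-form on this manifold is at least $(\rho_k+\frac12)^2-\frac14$. By cutting off, the same holds for every square-integrable form of finite energy.

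Exact eigenforms of degree $k$ come from coclosed eigenforms of degree $k-1$. So it suffices to consider a coclosed twisted $k$-form $\omega$ on $\Gamma\backslash\mathbb H^m$. Suppose that its eigenvalue is $\rho_k^2-\nu^2$ with $\nu>1$. The form $\psi(r)\omega$ is coclosed, and the Laplacian acts on $\psi$ by
$$-\psi''-(2\rho_k+1)\tanh(r)\,\psi'+\frac{\rho_k^2-\nu^2}{\cosh^2r}\,\psi$$
in $L^2(\mathbb R,\cosh^{2\rho_k+1}(r)\,dr)$.

The function $\psi=(\cosh r)^{-\rho_k-\nu}$ belongs to this space and has finite energy. Direct differentiation shows that it is an eigenfunction with eigenvalue
$$\big(\rho_k+\tfrac12\big)^2-\big(\nu-\tfrac12\big)^2<\big(\rho_k+\tfrac12\big)^2-\tfrac14.$$
This contradiction proves the bound.

For either parity, $k<\frac m2-1$ implies $\rho_k^2-c_m\ge\frac34$. The vanishing of $H^k(\Gamma,\varepsilon)$ follows by Hodge theory. ∎
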